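\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\re}{\operatorname{Re}}
\let\ve=\varepsilon
\let\ol=\overline
\let\wt=\widetilde

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The fourth moment with a character shift]{The fourth moment of Dirichlet $L$-functions with a character shift and an arbitrary twist}
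\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a prime. We evaluate, with a power saving, the mean of $|L(\frac12,\chi)|^2|L(\frac12,\chi\psi)|^2\chi(a)$ over the even characters $\chi$ modulo $q$. The formula is uniform over all non-trivial even characters $\psi$ modulo $q$ and all reduced residues $a$, with no restriction on their size. It follows that this moment of degree four can be evaluated and mollified on every coset of every subgroup of index at most a small power of $q$. We also obtain an asymptotic formula for a moment of degree sixteen, namely the eighth power of the Gowers $U^3$-norm of $|L(\frac12,\chi)|^2$. The proof does not use the spectral theory of automorphic forms.
\end{abstract}

\maketitle

\section{Introduction}

Moments are the main source of unconditional information on central values in a family of $L$-functions. For the Dirichlet $L$-functions to a prime modulus $q$, J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith \cite{CFKRS05} predict that
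\begin{equation}\label{conj}
\frac1{q-2}\sideset{}{^*}\sum_{\chi\bmod q}|L(\tfrac12,\chi)|^{2k}=P_{k^2}(\log q)+O\big(q^{-\frac12+\ve}\big),
\end{equation}
where the sum is over primitive characters and $P_{k^2}$ is a polynomial of degree $k^2$. No asymptotic formula is known for $k>2$. For $k=2$, the leading term is due to D. R. Heath-Brown \cite{HB81} and the first power saving to M. P. Young \cite{You11}. The saving was enlarged in \cite{BFKMM17}, and X. Wu \cite{Wu23} treated general moduli.

Applications call for more than \eqref{conj}. One shifts the four $L$-functions against each other and inserts a twist $\chi(h)\ol\chi(k)$. After work of B. Hough \cite{Hou16} and R. Zacharias \cite{Zac19a}, this was done for general moduli by P. Gao, X. Wu and L. Zhao \cite{GWZ25}. Their error term is $q^{-\frac1{20}+\ve}(h+k)^{\frac3{10}}$, and their mollifier has length $q^{\frac1{22}-\ve}$.

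In these results the shifts and the twist are small compared with the family. The characters modulo $q$ form a group, so the full set of shifts consists of the translations $\chi\mapsto\chi\psi$, and the full set of twists consists of the functions $\chi\mapsto\chi(a)$.

A translation by a character of conductor $q$ is the counterpart of a shift of size $T$ in the correlations of $\zeta(\frac12+it)$ studied by V. Chandee \cite{Cha11}. With such translations Zacharias \cite{Zac19b} evaluated a moment of degree three. Degree four is reached in the work of H. M. Bui, A. Florea and M. B. Milinovich \cite{BFM26}, where the translating characters have conductors that are small compared with $q$.

A typical residue $a$ cannot be written as $\pm h\ol k$ with $hk\le q^{1-\ve}$. Twists of this size occur in the unipotent mixing conjecture of V. Blomer and Ph. Michel \cite{BM23}, who obtained a logarithmic saving for them in the case of cusp forms.

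Our purpose is to evaluate a moment of degree four in which both the translation and the twist are unrestricted.

Throughout, $q$ is a large prime, $\mG=\F_q^\times/\{\pm1\}$, and $\mX=\widehat{\mG}$ is the group of all even characters modulo $q$. We write $\E$ for the average over a finite set. For $\psi\in\mX$ and $a\in\mG$, put
\[
\mM_\psi(a)=\E_{\chi\in\mX}|L(\tfrac12,\chi)|^2\,|L(\tfrac12,\chi\psi)|^2\,\chi(a).
\]

The main term requires some notation. The \emph{height} of a positive rational $r=m/n$ in lowest terms is $H(r)=mn$. Unless stated otherwise, $r,r',\rho$ denote positive rationals whose height is prime to $q$. For $a\in\mG$ we choose a rational $\rho_a\equiv\pm a\pmod q$ of least height, and we set $H(a)=H(\rho_a)$. Thus $H(a)<q$. Define
\begin{equation}\label{Zdef}
Z_{\psi,\rho}(s_1,s_2)=\sum_r\frac{\psi(r)}{H(r)^{\frac12+s_1}H(\rho r)^{\frac12+s_2}}.
\end{equation}
For non-trivial $\psi$ this series continues holomorphically to a neighbourhood of the origin (Lemma \ref{lemZ}). With Euler's constant $\gamma$, let $c_0=\gamma-\frac\pi2-\log8\pi$ and $\lambda=\log q+c_0$, and put
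\[
\fM_\psi(a)=\Big(\lambda+\frac{\partial}{\partial s_1}\Big)\Big(\lambda+\frac{\partial}{\partial s_2}\Big)Z_{\psi,\rho_a}(s_1,s_2)\Big|_{s_1=s_2=0}.
\]

\subsection{Main results}

\begin{theorem}\label{thm1}
There is an absolute constant $\delta>0$ such that, for every non-trivial $\psi\in\mX$ and every $a\in\mG$,
\[
\mM_\psi(a)=\fM_\psi(a)+O(q^{-\delta}),
\]
with an absolute implied constant. Moreover $\fM_\psi(a)\ll q^\ve H(a)^{-\frac12}$. In particular,
\begin{equation}\label{untwisted}
\E_{\chi\in\mX}|L(\tfrac12,\chi)L(\tfrac12,\chi\psi)|^2=\Big(\lambda+\frac{d}{ds}\Big)^2\frac{L(1+s,\psi)L(1+s,\ol\psi)}{\zeta(2+2s)}\Big|_{s=0}+O(q^{-\delta}).
\end{equation}
\end{theorem}

Because all twists are allowed, we can mollify the moment and restrict it to a thin subfamily at the same time. Let
\[
A(\chi)=\sum_{n\le y}\frac{\alpha_n\chi(n)}{\sqrt n},\qquad \alpha_n\ll n^\ve,\quad 1\le y<q.
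\]

\begin{theorem}\label{thm2}
Let $\mH$ be a subgroup of $\mX$ of index $d$, with annihilator $\mH^\perp\subset\mG$. For every $\xi\in\mX$ and every non-trivial $\psi\in\mX$,
\[
\E_{\chi\in\xi\mH}|L(\tfrac12,\chi)L(\tfrac12,\chi\psi)A(\chi)|^2=\sum_{b\in\mH^\perp}\ol\xi(b)\sum_{m,n\le y}\frac{\alpha_m\ol{\alpha_n}}{\sqrt{mn}}\,\fM_\psi(bm\ol n)+O\big(dy\,q^{-\delta+\ve}\big).
\]
\end{theorem}

Uniformity in $\psi$ and $a$ together also gives a moment of much higher degree.

\begin{theorem}\label{thm3}
There are an absolute constant $\delta'>0$ and a polynomial $P$ of degree $8$ with positive leading coefficient, given in \eqref{Pdef}, such that
\[
\E_{\chi,\psi_1,\psi_2,\psi_3\in\mX}\ \prod_{e\in\{0,1\}^3}\big|L(\tfrac12,\chi\psi_1^{e_1}\psi_2^{e_2}\psi_3^{e_3})\big|^2=P(\lambda)+O(q^{-\delta'}).
\]
\end{theorem}

\begin{remark}
We comment on the scope of these results.
\begin{itemize}
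\item The formula of \cite{GWZ25} has a small error term only when $h+k<q^{\frac16}$, whereas Theorem \ref{thm1} covers every residue. We know of no earlier evaluation of \eqref{untwisted} for a character $\psi$ of conductor $q$.

\item The $L$-function in Theorem \ref{thm2} has conductor $q^4$, and the family may have as few as $q^{1-\delta/2}$ members. This lies beyond the range of the large sieve. For composite moduli, I. Petrow and M. P. Young \cite{PY23} bound the fourth moment on certain cosets by using a divisor of the modulus, which a prime does not provide.

\item Take $A=1$ and $d\le q^{\delta/2}$ in Theorem \ref{thm2}. The terms $b\ne1$ are absorbed by the error unless some $\rho_b=h/k\neq1$ has $hk\le q^{3\delta}$, and in that case $q\mid h^{2d}-k^{2d}$. Counting the prime factors of these numbers shows that this happens for $O(Q^{5\delta})$ primes $q\le Q$. For all other primes, every such coset has the same mean \eqref{untwisted} as the whole family, up to $O(q^{-\delta/2+\ve})$.

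\item If $L(s,\psi)$ has no zeros in a fixed half-plane $\re s>\sigma_0$ with $\sigma_0<1$, as announced in \cite{OAI26}, then \eqref{untwisted} is asymptotic to $\frac6{\pi^2}|L(1,\psi)|^2\log^2q$. Our proofs do not use this.

\item We do not reach the square-root error term in \eqref{conj}, nor any $k\ge3$. We do not improve the exponents of \cite{GWZ25}, which concern the trivial character $\psi$. Our $\delta$ is very small, our modulus is prime, and the moment with four unrelated translations is not treated.
\end{itemize}
\end{remark}

\subsection{Character sums over pairs of lattices}

The works \cite{You11,Wu23,GWZ25} expand the product of all four $L$-functions and arrive at shifted convolution sums. We expand the two absolute squares separately and keep all fractions in lowest terms. This leads to the functions
\begin{equation}\label{fdef}
f(x)=\sum_{\substack{(m,n)=1\\ m\equiv xn\ (\mathrm{mod}\ q)}}W\Big(\frac mM,\frac nN\Big)\qquad(x\in\F_q).
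\end{equation}
Here $M,N\ge1$, and $W$ is a real function of class $C^1$, supported in $[\frac12,2]^2$, with $|W|\le1$ and $|\nabla W|\le1$. We say that $f$ has \emph{shape} $(M,N)$. The following estimate is the core of the paper.

\begin{theorem}\label{thm4}
There is an absolute constant $\delta_0\in(0,10^{-8}]$ with the following property. Let $f_1,f_2$ have shapes $(M_1,N_1)$, $(M_2,N_2)$ with $M_iN_i\le q^{1+\delta_0}$. Then, for every non-trivial character $\psi$ modulo $q$ and every $c\in\F_q^\times$,
\[
\sum_{x\in\F_q^\times}\psi(x)f_1(x)f_2(cx)\ll q^{1-\delta_0},
\]
with an absolute implied constant.
\end{theorem}

When $c$ has small height and $M_i\asymp N_i$, this is a sum over a twisted Hecke orbit of the kind studied by \'E. Fouvry, E. Kowalski and Ph. Michel \cite{FKM15}. The difficulty lies in the uniformity in $c$ and in the shapes.

Suppose first that the two boxes are not stretched in opposite directions. We show that the string $f(x+1),\dots,f(x+T)$ can take only polynomially many forms in $T$, up to a small error. A high moment then removes $f_1$ from the sum. A second application, with a longer string and a different step, removes $f_2$, and Weil's bound finishes the estimate. High moments of short character sums go back to H. Davenport and P. Erd\H{o}s \cite{DE52} and D. A. Burgess \cite{Bur63}. Counting short orbit segments to prove non-correlation is familiar from work on M\"obius disjointness, for instance \cite{HWY19}.

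If the boxes are stretched in opposite directions, then $f_1$ and $f_2$ are almost invariant under opposite unipotent elements. We then use the expansion theory of J. Bourgain and A. Gamburd \cite{BG08}, in the way that Bourgain \cite{Bou12} and I. D. Shkredov \cite{Shk21} did for modular hyperbolas.

\subsection{Notation}
The letter $\ve$ stands for a small positive number, not always the same, on which implied constants may depend. A bar over a residue denotes its inverse modulo $q$. We write $\zeta_q(s)=(1-q^{-s})\zeta(s)$, and $\wt V$ for the Mellin transform of $V$. Norms $\|\cdot\|_2$ on finite sets refer to counting measure.

\section{Auxiliary lemmas}

\subsection{Approximate functional equation}
Let
\[
\wt V(s)=\frac{2\zeta(1+2s)}{s\,\pi^s}\,\frac{\Gamma(\frac14+\frac s2)^2}{\Gamma(\frac14)^2},\qquad V(y)=\frac1{2\pi i}\int_{(1)}\wt V(s)y^{-s}\,ds.
\]
Near $s=0$ we have $\wt V(s)=s^{-2}+c_0s^{-1}+O(1)$. Moving the contour gives
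\begin{equation}\label{Vbounds}
y^jV^{(j)}(y)\ll_{j,C}\frac{1+|\log y|}{(1+y)^{C}},\qquad V(y)=c_0-\log y+O(y^{\frac14})
\end{equation}
for all $j,C\ge0$. Put
\[
w(r)=H(r)^{-\frac12}V\big(H(r)/q\big),
\]
so that $w(1/r)=w(r)$.

\begin{lemma}\label{lemafe}
For every non-trivial $\chi\in\mX$, we have $|L(\frac12,\chi)|^2=\sum_rw(r)\chi(r)+O(q^{-100})$.
\end{lemma}

\begin{proof}
The function $(q/\pi)^s\Gamma(\frac14+\frac s2)^2L(\frac12+s,\chi)L(\frac12+s,\ol\chi)$ is entire and even. Integrating it against $ds/s$ gives
\[
|L(\tfrac12,\chi)|^2=2\sum_{m,n\ge1}\frac{\chi(m)\ol\chi(n)}{\sqrt{mn}}\,\frac1{2\pi i}\int_{(1)}\frac{\Gamma(\frac14+\frac s2)^2}{\Gamma(\frac14)^2}\Big(\frac{\pi mn}q\Big)^{-s}\frac{ds}s.
\]
Summing over the greatest common divisor $g=(m,n)$ produces the factor $\zeta_q(1+2s)$. The missing terms with $q\mid g$ have $mn\ge q^2$, so they may be restored with an error $O(q^{-100})$.
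\end{proof}

\subsection{Lattice points}

\begin{lemma}\label{lemlattice}
Let $\Lambda\subset\R^2$ be a lattice of covolume $\Delta$, and let $\mathcal B$ be a rectangle of area $|\mathcal B|$ centred at the origin. Then either $\Lambda\cap\mathcal B$ lies on a line through the origin, or $\#(\Lambda\cap\mathcal B)\ll|\mathcal B|/\Delta$. In both cases $\mathcal B$ contains $O(1+|\mathcal B|/\Delta)$ primitive vectors of $\Lambda$.
\end{lemma}

\begin{proof}
Suppose that the $n$ points of $\Lambda\cap\mathcal B$ are not collinear. Then $n\ge5$, and their convex hull splits into at least $n-2$ lattice triangles, each of area at least $\Delta/2$. A line through the origin carries at most two primitive vectors.
\end{proof}

\begin{lemma}\label{lemsep}
If $\rho\ne\rho'$ and $\rho\equiv\pm\rho'\pmod q$, then $2H(\rho)H(\rho')\ge q$.
\end{lemma}

\begin{proof}
With $\rho=h/k$ and $\rho'=h'/k'$, one of the non-zero integers $hk'\pm h'k$ is divisible by $q$.
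\end{proof}

\subsection{Character sums}
Let $\psi$ be a character modulo $q$ of order $d>1$. We use Weil's bound \cite[Theorem 11.23]{IK04} in the following form. If $z_1,\dots,z_J\in\F_q$ are distinct and the integers $n_1,\dots,n_J$ are not all divisible by $d$, then
\begin{equation}\label{weil}
\sum_{x\ne -z_1,\dots,-z_J}\ \prod_{j\le J}\psi(x+z_j)^{n_j}\ll J\sqrt q.
\end{equation}
We also use Burgess's bound $L(\frac12+it,\psi)\ll q^{\frac3{16}+\ve}(1+|t|)$ from \cite{Bur63}. By the Phragm\'en--Lindel\"of principle it implies
\begin{equation}\label{burgess}
L(1-\sigma+it,\psi)\ll q^{\frac{3\sigma}8+\ve}(1+|t|)\qquad(0\le\sigma\le\tfrac12).
\end{equation}

\subsection{Expansion in $\SL_2(\F_q)$}

\begin{lemma}[{\cite[Proposition 2]{BG08}}]\label{lemBG}
For every $\beta\in(0,\frac34)$ there is $\kappa>0$ such that the following holds for all large primes $q$. Let $\nu$ be a symmetric probability measure on $\SL_2(\F_q)$. Suppose that $\|\nu\|_\infty<q^{-\beta}$, that $\|\nu\|_2>q^{-\frac32+\beta}$, and that $(\nu*\nu)(K)<q^{-\beta}$ for every proper subgroup $K$. Then $\|\nu*\nu\|_2<q^{-\kappa}\|\nu\|_2$.
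\end{lemma}

We need two classical facts as well. By Dickson's classification, a proper subgroup of $\SL_2(\F_q)$ either has order at most $120$ or preserves a set of one or two points of $\mathbb P^1(\F_{q^2})$. By a theorem of Frobenius, every non-trivial irreducible representation of $\SL_2(\F_q)$ has dimension at least $(q-1)/2$.

\section{Decomposition of the moment}\label{secdec}

Fix a non-trivial $\psi\in\mX$ and $a\in\mG$, and write $\rho=\rho_a$. We apply Lemma \ref{lemafe} to $\ol\chi$ and to $\chi\psi$. The lemma does not apply when $\chi$ or $\chi\psi$ is trivial. However, $\sum_r|w(r)|\ll q^{\frac12+\ve}$ and $|L(\frac12,\psi)|^2\ll q^{\frac38+\ve}$, so using the same expansion for these two characters changes the mean by $O(q^{-\frac18+\ve})$. Orthogonality on $\mG$ now gives
\begin{equation}\label{opened}
\mM_\psi(a)=\sum_{r'\equiv\pm ar\ (\mathrm{mod}\ q)}\psi(r)w(r)w(r')+O(q^{-\frac18+\ve}).
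\end{equation}

Let $\eta\in(0,\frac1{10})$ be a constant, to be chosen in Section \ref{secproofs}. Fix a smooth function $\omega$ with values in $[0,1]$ that vanishes on $(0,1]$ and equals $1$ on $[2,\infty)$. We isolate the fractions of large height by setting
\[
V^\sharp(y)=V(y)\,\omega(q^\eta y),\qquad w^\sharp(r)=H(r)^{-\frac12}V^\sharp\big(H(r)/q\big).
\]
The terms of \eqref{opened} with $r'=\rho r$ are called diagonal. For a weight $v$ put
\[
\mD(v)=\sum_r\psi(r)v(r)v(\rho r).
\]
Then \eqref{opened} becomes
\begin{equation}\label{decomp}
\mM_\psi(a)=\mD(w)-\mD(w^\sharp)+\mathcal R+\mathcal S+O(q^{-\frac18+\ve}),
\end{equation}
where
\begin{align*}
\mathcal R&=\sum_{\substack{r'\equiv\pm ar\ (\mathrm{mod}\ q)\\ r'\ne\rho r}}\psi(r)\big(w(r)w(r')-w^\sharp(r)w^\sharp(r')\big),\\
\mathcal S&=\sum_{r'\equiv\pm ar\ (\mathrm{mod}\ q)}\psi(r)w^\sharp(r)w^\sharp(r').
\end{align*}
The diagonal sums are evaluated in Section \ref{secdiag}, and $\mathcal R$ is bounded by counting in Section \ref{secsmall}. The sum $\mathcal S$ requires cancellation. It is controlled by Theorem \ref{thm4}, whose two cases occupy Sections \ref{secpar} and \ref{sectrans}.

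\section{Diagonal terms}\label{secdiag}

\begin{lemma}\label{lemZ}
With $s=s_1+s_2$, we have
\[
Z_{\psi,\rho}(s_1,s_2)=\frac{L(1+s,\psi)L(1+s,\ol\psi)}{\zeta_q(2+2s)}\,Y_{\psi,\rho}(s_1,s_2),
\]
where $Y_{\psi,1}=1$ and $Y_{\psi,\rho}$ is holomorphic for $\re s_1,\re s_2>-\frac12$. If $0\le\sigma\le\frac14$ and $\re s_1,\re s_2\ge-\sigma$, then
\[
Y_{\psi,\rho}(s_1,s_2)\ll H(\rho)^{-\frac12+\sigma+\ve}.
\]
\end{lemma}

\begin{proof}
The series \eqref{Zdef} is an Euler product over the primes $p\ne q$. If $p$ occurs in $\rho$ with exponent $\nu$, the factor at $p$ is
\[
Z_p=\sum_{j\in\Z}\psi(p)^jp^{-|j|(\frac12+s_1)-|j+\nu|(\frac12+s_2)}.
\]
For $\nu=0$ this equals
\[
Z_p^0=\frac{1-x^2}{(1-\psi(p)x)(1-\ol\psi(p)x)},\qquad x=p^{-1-s}.
\]
Hence $Y_{\psi,\rho}=\prod_{p\mid H(\rho)}Z_p/Z_p^0$. For $\re s_1,\re s_2\ge-\sigma$ we have $|x|\le2^{-\frac12}$, so that $1/Z_p^0\ll1$, and we have $Z_p\ll(|\nu|+1)p^{-|\nu|(\frac12-\sigma)}$. Multiplying these bounds proves the lemma.
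\end{proof}

\begin{lemma}\label{lemdiag}
We have
\[
\mD(w)=\fM_\psi(a)+O(q^{-\frac1{16}+\ve}),\qquad \mD(w^\sharp)\ll q^{-\frac1{16}+\frac\eta4+\ve},\qquad \fM_\psi(a)\ll q^\ve H(a)^{-\frac12}.
\]
\end{lemma}

\begin{proof}
Mellin inversion gives
\begin{equation}\label{mellin}
\mD(w)=\frac1{(2\pi i)^2}\int_{(\ve)}\int_{(\ve)}\wt V(s_1)\wt V(s_2)\,q^{s_1+s_2}Z_{\psi,\rho}(s_1,s_2)\,ds_1\,ds_2.
\end{equation}
By Lemma \ref{lemZ} and \eqref{burgess},
\begin{equation}\label{Zbound}
q^{s_1+s_2}Z_{\psi,\rho}(s_1,s_2)\ll q^{-\frac1{16}+\ve}(1+|s_1|+|s_2|)^2
\end{equation}
whenever $\re s_1,\re s_2\ge-\frac14$ and $\re(s_1+s_2)=-\frac14+O(\ve)$.

We move $s_1$ to the line $\re s_1=-\frac14$, passing only the double pole at $0$. In the residue we then move $s_2$ in the same way. Both shifted integrals are $O(q^{-\frac1{16}+\ve})$ by \eqref{Zbound}; for the second one, write the residue as an integral over $|s_1|=1/\log q$. The double residue is $\fM_\psi(a)$.

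Formula \eqref{mellin} also holds for $w^\sharp$, with $\wt{V^\sharp}$ in place of $\wt V$. This transform is entire and decays rapidly in vertical strips. On $\re s=-\frac18$ it is $O(q^{\frac\eta8+\ve}(1+|s|)^{-4})$ by \eqref{Vbounds}. Moving both variables to this line proves the second estimate.

The third estimate follows from Lemma \ref{lemZ} and Cauchy's formula on the circles $|s_i|=1/\log q$.
\end{proof}

\section{Off-diagonal terms of small height}\label{secsmall}

\begin{lemma}\label{lemR}
We have $\mathcal R\ll q^{-\frac\eta2+\ve}$.
\end{lemma}

\begin{proof}
By \eqref{Vbounds} we may assume that $H(r),H(r')\le q^{1+\ve}$. A term of $\mathcal R$ vanishes unless one of these heights is at most $2q^{1-\eta}$. Write $r=m_1/n_1$ and $r'=m_2/n_2$ in lowest terms, and put $m=m_2n_1$, $n=m_1n_2$. The divisor bound gives
\[
\mathcal R\ll q^{-100}+q^\ve\sum_{\substack{m\equiv\pm an\ (\mathrm{mod}\ q),\ q\nmid mn\\ mn\le 2q^{2-\eta+\ve},\ m/n\ne\rho}}(mn)^{-\frac12}.
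\]
Fix the sign and a dyadic box $M\le m<2M$, $N\le n<2N$. We apply Lemma \ref{lemlattice} to the lattice defined by the congruence, which has covolume $q$, and to the rectangle $[-2M,2M]\times[-2N,2N]$.

If the lattice points are not collinear, the box contributes $O(\sqrt{MN}/q)$, which is $O(q^{-\frac\eta2+\ve})$.

Otherwise all pairs $(m,n)$ in the box have the same ratio $\rho'\ne\rho$, and they contribute $O(H(\rho')^{-\frac12})$. Here $\rho'\equiv\pm a$, so $H(\rho')\ge H(\rho)$, and Lemma \ref{lemsep} gives $2H(\rho')^2\ge q$. The contribution is therefore $O(q^{-\frac14})$.
\end{proof}

\section{Parallel boxes}\label{secpar}

In this section and the next we put
\[
T_0=\big\lceil q^{10^{-8}}\big\rceil,
\]
and all shapes $(M,N)$ satisfy $MN\le qZ$, where $1\le Z\le T_0$.

For a function $f$ as in \eqref{fdef}, consider the lattice
\[
\Lambda_x=\{(m/M,n/N):\ m,n\in\Z,\ m\equiv xn\ (\mathrm{mod}\ q)\}.
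\]
Its covolume is $q/(MN)\ge1/Z$. A point of $\Lambda_x$ in the support of $W$ has $1\le mn\le4qZ<q^2$, so $q$ does not divide the greatest common divisor of $m$ and $n$. Such a point is therefore primitive in $\Lambda_x$ exactly when $m$ and $n$ are coprime.

For $t\in\Z$, the shear $\sigma_t(y_1,y_2)=(y_1+tNy_2/M,\,y_2)$ maps $\Lambda_x$ onto $\Lambda_{x+t}$. Hence
\begin{equation}\label{shear}
f(x+t)=\sum_{\substack{v\in\Lambda_x\\ v\text{ primitive}}}W(\sigma_tv).
\end{equation}
Taking $t=0$ and using Lemma \ref{lemlattice}, we see that
\begin{equation}\label{fbounded}
f(x)\ll Z.
\end{equation}

\subsection{Short strings of values}

\begin{lemma}\label{lemstrings}
Let $T\ge T_0$ be an integer, and let $f$ have shape $(M,N)$ with $N\le TM$. Then $\F_q$ can be split into $O(T^{80})$ classes such that
\[
f(x+t)-f(x'+t)\ll T^{-1}\qquad(1\le t\le T)
\]
whenever $x$ and $x'$ lie in the same class. The implied constants are absolute.
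\end{lemma}

\begin{proof}
For $1\le t\le T$, only vectors in $\mathcal B=[-4T^2,4T^2]\times[-2,2]$ contribute to \eqref{shear}. They have length at most $5T^2$. We attach to each $x$ a set $\mathcal J\subset\Z^2$ and two vectors $v_1,v_2$.

If $\Lambda_x\cap\mathcal B$ is collinear, take $\mathcal J=\{(\pm1,0)\}$ and $v_2=0$. Let $v_1$ be a primitive vector of $\Lambda_x$ in $\mathcal B$, or $0$ if there is none.

Otherwise let $v_1,v_2$ be a basis of $\Lambda_x$ realizing its successive minima. Then $|v_1|,|v_2|\le5T^2$. If $iv_1+jv_2\in\mathcal B$, Cramer's rule gives $|i|,|j|\le25T^4Z\le25T^5$. In this case we take for $\mathcal J$ the set of all coprime pairs $(i,j)$ with $|i|,|j|\le25T^5$.

In both cases
\[
f(x+t)=\sum_{(i,j)\in\mathcal J}W\big(\sigma_t(iv_1+jv_2)\big)\qquad(1\le t\le T).
\]
The sum has $O(T^{10})$ terms, and each is a Lipschitz function of $(v_1,v_2)$ with constant $O(T^7)$. We cut $[-5T^2,5T^2]^4$ into $O(T^{80})$ cubes of side $T^{-18}$. We then classify $x$ by the set $\mathcal J$, for which there are two possibilities, and by the cube containing $(v_1,v_2)$.
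\end{proof}

\subsection{Removing a factor}
We call a tuple \emph{non-degenerate} if some value occurs in it exactly once.

\begin{lemma}\label{lemremove}
Let $k,T\ge1$ be integers, let $C\ge1$, and let $F,G:\F_q\to\C$ be bounded by $1$. Assume the following.
\begin{enumerate}
\item[(i)] The set $\F_q$ splits into at most $CT^{k/2}$ classes such that $|F(x+t)-F(x'+t)|\le C/T$ for $1\le t\le T$ whenever $x,x'$ lie in the same class.
\item[(ii)] For every non-degenerate $(t_1,\dots,t_{2k})\in\{1,\dots,T\}^{2k}$,
\[
\Big|\E_{x\in\F_q}\prod_{i\le k}G(x+t_i)\ol{G(x+t_{k+i})}\Big|\le CT^{-k}.
\]
\end{enumerate}
Then $\E_{x}F(x)G(x)\ll_{k,C}T^{-\frac14}$.
\end{lemma}

\begin{proof}
Let $\mathcal Y$ contain one point from each class. We average over the shifts $x\mapsto x+t$, and then apply (i) and H\"older's inequality. This gives
\begin{align*}
\Big|\E_xF(x)G(x)\Big|&\le\frac CT+\E_x\max_{y\in\mathcal Y}\Big|\E_{1\le t\le T}F(y+t)G(x+t)\Big|\\
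&\le\frac CT+\bigg(\sum_{y\in\mathcal Y}\E_x\Big|\E_{1\le t\le T}F(y+t)G(x+t)\Big|^{2k}\bigg)^{\frac1{2k}}.
\end{align*}
Now expand the power. A degenerate tuple has at most $k$ distinct entries, so there are at most $k^{2k}T^k$ such tuples. By (ii), the mean over $x$ is at most $(k^{2k}+C)T^{-k}$ for each $y$. Since $|\mathcal Y|\le CT^{k/2}$, the lemma follows.
\end{proof}

\subsection{The estimate for parallel boxes}

\begin{proposition}\label{proppar}
Suppose that $N_1\le T_0M_1$ and $N_2\le T_0M_2$. For every non-trivial character $\psi$ and every $c\in\F_q^\times$,
\[
\E_{x\in\F_q}\psi(x)f_1(x)f_2(cx)\ll Z^2T_0^{-\frac14}.
\]
\end{proposition}

\begin{proof}
By \eqref{fbounded} we can write $f_i=C_0ZF_i$ with $|F_i|\le1$ and an absolute constant $C_0\ge1$. We apply Lemma \ref{lemremove} with
\[
k=160,\qquad T=T_0,\qquad F=F_1,\qquad G(x)=\psi(x)F_2(cx).
\]
Condition (i) is Lemma \ref{lemstrings}.

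To check (ii), fix a non-degenerate $(t_1,\dots,t_{320})\in\{1,\dots,T_0\}^{320}$. After the substitution $x\mapsto\ol cx$, we must show that
\begin{equation}\label{inner}
\E_xF^*(x)G^*(x)\ll T_0^{-160},
\end{equation}
where
\[
F^*(x)=\prod_{i\le320}F_2(x+ct_i),\qquad G^*(x)=\prod_{i\le160}\psi(x+ct_i)\ol\psi(x+ct_{160+i}).
\]
We apply Lemma \ref{lemremove} a second time, now to $F^*$ and $G^*$, with
\[
k^*=51200,\qquad T^*=T_0^{640}.
\]
Its conclusion is exactly \eqref{inner}, so it remains to verify its two conditions.

Lemma \ref{lemstrings}, with $T^*$ in place of $T$, gives a partition for $F_2$. Translating it gives a partition for each of the $320$ factors of $F^*$. Their common refinement has $O((T^*)^{25600})$ classes. Since $25600=k^*/2$, condition (i) holds.

For (ii), let $(u_1,\dots,u_{2k^*})\in\{1,\dots,T^*\}^{2k^*}$ be non-degenerate. Define integer-valued functions on $\F_q$ by
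\[
\alpha=\sum_{i\le160}\big(\mathbf 1_{\{ct_i\}}-\mathbf 1_{\{ct_{160+i}\}}\big),\qquad \alpha'=\sum_{j\le k^*}\big(\mathbf 1_{\{u_j\}}-\mathbf 1_{\{u_{k^*+j}\}}\big).
\]
For all but $O(1)$ values of $x$, the product in (ii) equals $\prod_z\psi(x+z)^{n(z)}$, where $n=\alpha*\alpha'$ is the additive convolution.

Let $\ell$ be a prime dividing the order of $\psi$. We claim that $\ell\nmid n(z)$ for some $z$. Let $\mathcal A$ and $\mathcal A'$ be the sets on which $\alpha$ and $\alpha'$, respectively, are not divisible by $\ell$. Both sets have bounded size. Both are non-empty, because the tuples are non-degenerate and $T^*<q$. As $q$ is large, Dirichlet's theorem on simultaneous approximation provides $e\in\F_q^\times$ such that every element of $e(\mathcal A\cup\mathcal A')$ has a representative in $(-q/4,q/4)$. Let $z_1\in\mathcal A$ and $z_2\in\mathcal A'$ be the elements for which this representative is largest. Then $z_1+z_2$ has no other representation in $\mathcal A+\mathcal A'$. Hence $n(z_1+z_2)\equiv\alpha(z_1)\alpha'(z_2)\not\equiv0\pmod\ell$, as claimed.

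By \eqref{weil}, the mean in (ii) is $O(q^{-\frac12})$. This suffices, since
\[
(T^*)^{k^*}=T_0^{32768000}\ll q^{\frac13}.\qedhere
\]
\end{proof}

\section{Transversal boxes}\label{sectrans}

Let $B=\lceil T_0^{1/2}\rceil$.

\begin{lemma}\label{lemexp}
There is an absolute constant $\delta_1>0$ such that, for every non-trivial character $\psi$, every $c\in\F_q^\times$ and all $F,G:\F_q\to\C$,
\[
\Big|\E_{1\le b,b'\le B}\ \sum_{x\in\F_q^\times}\psi(x)F(x+b)G(c\ol x+b')\Big|\le q^{-\delta_1}\|F\|_2\|G\|_2.
\]
\end{lemma}

\begin{proof}
Consider the space of functions $\Phi$ on $\F_q^2\setminus\{0\}$ that satisfy $\Phi(tv)=\psi(t)\Phi(v)$, with the norm
\[
\|\Phi\|^2=|\Phi(1,0)|^2+\sum_{z\in\F_q}|\Phi(z,1)|^2.
\]
The group $\SL_2(\F_q)$ acts unitarily on this space by $(\pi(g)\Phi)(v)=\Phi(g^{-1}v)$. An invariant function is constant, and hence zero because $\psi$ is non-trivial. So $\pi$ does not contain the trivial representation.

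Define $\Phi$ by $\Phi(z,1)=G(-cz)$ and $\Phi(1,0)=0$, so that $\|\Phi\|=\|G\|_2$. Put
\[
g_{b,b'}=\begin{pmatrix}1&-\ol cb'\\0&1\end{pmatrix}\begin{pmatrix}0&-1\\1&0\end{pmatrix}\begin{pmatrix}1&-b\\0&1\end{pmatrix}.
\]
This matrix sends the column vector $(x+b,1)$ to $(-1-\ol cb'x,\,x)$. The value of $\Phi$ at that point is $\psi(x)G(c\ol x+b')$ if $x\ne0$, and $0$ if $x=0$. The expression to be bounded is therefore
\[
\sum_{z\in\F_q}F(z)\E_{b,b'}\big(\pi(g_{b,b'}^{-1})\Phi\big)(z,1).
\]
Let $\mu$ be the uniform measure on the $B^2$ distinct matrices $g_{b,b'}$. By the Cauchy--Schwarz inequality, it is enough to show that $\|\tau(\mu)\|\le q^{-\delta_1}$ for every non-trivial irreducible representation $\tau$.

We first show that $\mu$ gives little mass to cosets. On $\mathbb P^1(\F_{q^2})$ we have
\[
g_{b,b'}z=-\ol cb'-\frac1{z-b}.
\]
For given $z$ and $z'$, the equation $g_{b,b'}z=z'$ has at most $B$ solutions $(b,b')$. Indeed, $b$ determines $b'$ if $z'\ne\infty$, and $b=z$ if $z'=\infty$. Dickson's classification then gives
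\[
\mu(gK)\le\max(2/B,\,120/B^2)<q^{-\beta},\qquad\beta=10^{-9},
\]
for every $g$ and every proper subgroup $K$, including the trivial one.

Let $\check\mu(g)=\mu(g^{-1})$ and $\nu=\check\mu*\mu$. Every convolution power of $\nu$ is symmetric and is an average of left translates of $\mu$, so it obeys the same bound on cosets. We apply Lemma \ref{lemBG} to $\nu,\nu^{*2},\nu^{*4},\dots$ in turn. This shows that $\|\nu^{*n}\|_2\le q^{-\frac32+\beta}$ for some $n\le n_0$, where $n_0$ is an absolute constant.

Since $\tau(\nu)=\tau(\mu)^*\tau(\mu)$, Plancherel's formula and the theorem of Frobenius give
\[
\frac{q-1}2\,\|\tau(\mu)\|^{4n}\le q^3\|\nu^{*n}\|_2^2\le q^{2\beta}.
\]
Thus we may take $\delta_1=1/(8n_0)$.
\end{proof}

\begin{proposition}\label{proptrans}
Suppose that $M_1\ge T_0N_1$ and $M_2\ge T_0N_2$. For every non-trivial character $\psi$ and every $c\in\F_q^\times$,
\[
\sum_{x\in\F_q^\times}\psi(x)f_1(x)f_2(c\ol x)\ll qZ^2\big(T_0^{-\frac12}+q^{-\delta_1}\big).
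\]
\end{proposition}

\begin{proof}
For $0\le t\le B$, only vectors in $[-4,4]\times[-2,2]$ contribute to \eqref{shear}. There are $O(Z)$ primitive vectors in this rectangle, and $\sigma_t$ moves each of them by at most $2B/T_0$. Hence
\[
f_i(x+t)=f_i(x)+O\big(ZT_0^{-\frac12}\big)\qquad(1\le t\le B).
\]
We may therefore replace $f_1(x)f_2(c\ol x)$ by the mean of $f_1(x+b)f_2(c\ol x+b')$ over $1\le b,b'\le B$, at a total cost of $O(qZ^2T_0^{-\frac12})$. It remains to apply Lemma \ref{lemexp}, noting that $\|f_i\|_2\ll Z\sqrt q$ by \eqref{fbounded}.
\end{proof}

\section{Proof of Theorems \ref{thm1}--\ref{thm4}}\label{secproofs}

\subsection{Proof of Theorem \ref{thm4}}
If $f$ has shape $(M,N)$, interchanging $m$ and $n$ in \eqref{fdef} gives a function $f^\vee$ of shape $(N,M)$. It satisfies $f(x)=f^\vee(\ol x)$ for $x\ne0$. Consequently
\begin{equation}\label{invert}
\sum_{x\ne0}\psi(x)f_1(x)f_2(cx)=\sum_{x\ne0}\ol\psi(x)f_1^\vee(x)f_2^\vee(\ol cx).
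\end{equation}

If both ratios $M_i/N_i$ are at least $1/T_0$, we apply Proposition \ref{proppar}. If both are at most $T_0$, we apply it to the right side of \eqref{invert}.

In the remaining case one ratio exceeds $T_0$ and the other is less than $1/T_0$. By \eqref{invert} we may assume that $M_1/N_1>T_0$. Then $f_2(cx)=f_2^\vee(\ol c\,\ol x)$, and Proposition \ref{proptrans} applies to $f_1$ and $f_2^\vee$.

In all cases the sum is $O(Z^2q^{1-\delta_2})$, where $\delta_2=\min(\delta_1,\frac14\cdot10^{-8})$. The theorem follows with $\delta_0=\delta_2/3$ and $Z=q^{\delta_0}$. \qed

\subsection{Proof of Theorem \ref{thm1}}
Choose a smooth function $\Omega$, supported in $[\frac12,2]$, with $\sum_{j\ge0}\Omega(x/2^j)=1$ for $x\ge1$. For coprime $m$ and $n$ we then have
\[
w^\sharp(m/n)=\sum_{M,N}(MN)^{-\frac12}W_{M,N}\Big(\frac mM,\frac nN\Big),
\]
where $M,N$ run over powers of $2$ and
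\[
W_{M,N}(y_1,y_2)=\frac{\Omega(y_1)\Omega(y_2)}{\sqrt{y_1y_2}}\,V^\sharp\Big(\frac{MNy_1y_2}q\Big).
\]
The function $W_{M,N}$ vanishes unless $MN\ge\frac14q^{1-\eta}$. By \eqref{Vbounds}, it and its gradient are $O(\log q)$, and the terms with $MN>q^{1+\delta_0}$ contribute $O(q^{-100})$ to $\mathcal S$.

We sort the terms of $\mathcal S$ by the residue $x\equiv r\pmod q$. Apart from the negligible terms, $\mathcal S$ is then a sum of $O(\log^4q)$ expressions of the form
\[
\frac{O(\log^2q)}{\sqrt{M_1N_1M_2N_2}}\sum_{x\in\F_q^\times}\psi(x)f_1(x)f_2(\pm ax),\qquad \tfrac14q^{1-\eta}\le M_iN_i\le q^{1+\delta_0}.
\]
Theorem \ref{thm4} gives $\mathcal S\ll q^{\eta-\delta_0+\ve}$.

We now take $\eta=\delta_0/2$ and combine this bound with \eqref{decomp} and Lemmas \ref{lemdiag} and \ref{lemR}. This proves the asymptotic formula with $\delta=\delta_0/5$. The bound for $\fM_\psi(a)$ is part of Lemma \ref{lemdiag}. Finally, \eqref{untwisted} follows from Lemma \ref{lemZ} with $\rho=1$, since replacing $\zeta_q$ by $\zeta$ costs $O(q^{-2+\ve})$. \qed

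\subsection{Proof of Theorem \ref{thm2}}
The indicator function of $\xi\mH$ is $d^{-1}\sum_{b\in\mH^\perp}\ol\xi(b)\chi(b)$. The mean in Theorem \ref{thm2} therefore equals
\[
\sum_{b\in\mH^\perp}\ol\xi(b)\sum_{m,n\le y}\frac{\alpha_m\ol{\alpha_n}}{\sqrt{mn}}\,\mM_\psi(bm\ol n).
\]
We apply Theorem \ref{thm1} to each term and use $|\mH^\perp|=d$. \qed

\subsection{Proof of Theorem \ref{thm3}}
Write $F(\chi)=|L(\frac12,\chi)|^2$, and let $\mathcal U$ be the mean to be evaluated. The numbers $\mM_\psi(a)$ are the Fourier coefficients of the function $\chi\mapsto F(\chi)F(\chi\psi)$. Hence
\[
\mathcal U=\E_{\psi\in\mX}\sum_{a\in\mG}|\mM_\psi(a)|^4,\qquad \sum_{a\in\mG}|\mM_\psi(a)|^2=\E_\chi F(\chi)^2F(\chi\psi)^2.
\]
The classical fourth moment bound $\E F^2\ll q^\ve$ gives
\begin{equation}\label{parseval}
\mM_\psi(a)\ll q^\ve,\qquad\E_\psi\sum_a|\mM_\psi(a)|^2\ll q^\ve.
\end{equation}
By Burgess's bound $\E F^4\ll q^{\frac34+\ve}$, so the trivial character $\psi$ contributes $O(q^{-\frac14+\ve})$ to $\mathcal U$.

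Let $R=q^{\delta/10}$. If $\psi$ is non-trivial and $H(a)>R$, then $\mM_\psi(a)\ll q^\ve R^{-\frac12}$ by Theorem \ref{thm1}. By \eqref{parseval}, these terms contribute $O(q^\ve R^{-1})$.

By Lemma \ref{lemsep}, the remaining $a$ correspond bijectively to the $O(R^{1+\ve})$ rationals $\rho$ with $H(\rho)\le R$. For such $\rho$ and non-trivial $\psi$, Theorem \ref{thm1} and Lemma \ref{lemdiag} give
\[
\mM_\psi(\rho)=\sum_{H(r)\le q^{1+\ve}}\psi(r)w(r)w(\rho r)+O(q^{-\delta}).
\]

We shorten this sum on average over $\psi$. Lemma \ref{lemlattice}, applied to dyadic boxes, shows that each element of $\mG$ is represented by $O(q^\ve)$ of the rationals $r$ in the sum. Also $w(r)w(\rho r)\ll q^\ve R^{\frac12}/H(r)$. By orthogonality, the part with $H(r)>R^4$ therefore has mean square $O(q^\ve R^{-3})$ over $\psi\in\mX$. In the other part, \eqref{Vbounds} lets us replace $w$ by
\[
w_0(r)=\frac{\lambda-\log H(r)}{\sqrt{H(r)}}
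\]
with an error $O(q^{-\frac14+\ve}R^4)$. All these sums are $O(q^\ve)$ by the Cauchy--Schwarz inequality. It follows that
\[
\mathcal U=\sum_{H(\rho)\le R}\ \E_{\psi\in\mX}\Big|\sum_{H(r)\le R^4}\psi(r)w_0(r)w_0(\rho r)\Big|^4+O\big(q^\ve R^{-\frac12}\big).
\]

Since $2R^{16}<q$, Lemma \ref{lemsep} shows that the mean over $\psi$ detects the equation $r_1r_2=r_3r_4$. The main term is thus a truncation of the series
\begin{equation}\label{Pdef}
P(\lambda)=\sum_\rho\ \sum_{r_1r_2=r_3r_4}\ \prod_{i=1}^4\frac{(\lambda-\log H(r_i))(\lambda-\log H(\rho r_i))}{\sqrt{H(r_i)H(\rho r_i)}},
\end{equation}
in which the variables now run over all positive rationals.

Put $\Pi=\prod_iH(r_i)H(\rho r_i)$. Every prime that divides $\Pi$ does so at least four times. If it divides $H(\rho)$, then it divides each product $H(r_i)H(\rho r_i)$. Otherwise it divides $H(r_i)$ and $H(\rho r_i)$ for at least two indices $i$. Comparison with an Euler product now shows that $\sum\Pi^{-\frac13}$ converges.

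Every term omitted in the truncation has $\Pi>R$, so these terms contribute $O(q^\ve R^{-\frac17})$. The series \eqref{Pdef} is a polynomial of degree $8$ in $\lambda$. Its coefficients do not depend on $q$, and its leading coefficient is $\sum\Pi^{-\frac12}>0$. This proves the theorem with $\delta'=\delta/80$. \qed

\end{document}
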